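# Prime Decomposition for the ∞-Category of 3-Dimensional Bordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give generators and relations for the symmetric monoidal ∞-category of oriented 3-dimensional bordisms between 2-spheres. It is freely generated by a framed $E_3$-algebra $A$ with one $\mathrm{Diff}(P)$-invariant trace $\int_P A\to \mathbf 1$ for each closed irreducible 3-manifold $P$, subject only to nondegeneracy of the trace for $S^3$. We also prove an open–closed version, in which every compact oriented 3-manifold is a morphism, and a version for operads, which needs no duality.

**Contents.** 1. Introduction · 2. Field Theories as Monoidal Sections · 3. The Cutting Theorem · 4. Directed Pieces · 5. Classification of Field Theories

## 1. Introduction

A topological field theory is a symmetric monoidal functor out of a category of bordisms, so classifying field theories amounts to presenting that category. The model case is dimension two. The category of circles and diffeomorphism classes of oriented surfaces is freely generated by a commutative Frobenius algebra [Ab].

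Many field theories take values in chain complexes or spectra. For these one must retain the diffeomorphism groups of the bordisms, and work with an ∞-category $\mathrm{Bord}_d$ whose mapping spaces are moduli spaces of manifolds. Presentations are then much harder to find. Costello [Co] classified open 2-dimensional theories in rational chain complexes, and Barkan and Steinebrunner have announced the version for an arbitrary target (see [BSZ, §1] and [St]). There the generator is an $E_1$-algebra $A$ with a nondegenerate rotation-invariant trace $\int_{S^1}A\to\mathbf 1$. The analogous statement for bordisms between circles is false (Remark 5.2.4).

In dimension three, Juhász [Ju] has classified theories valued in vector spaces. The value of a theory on $S^2$ is its algebra of local operators. The structure of this algebra is encoded by the full subcategory $\mathrm{Sph}\subset\mathrm{Bord}_3$ on disjoint unions of 2-spheres, to which every closed oriented 3-manifold contributes morphisms. Li [Li] recently showed that the homotopy category of $\mathrm{Sph}$ is freely generated by a commutative Frobenius algebra with one element for each nontrivial irreducible 3-manifold. He leaves open the problem of what replaces this description for the ∞-category itself, and conjectures a model for the endomorphism operad of $S^2$.

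The difficulty is that the spheres in a Kneser–Milnor prime decomposition are not unique up to isotopy. For instance, a diffeomorphism can slide one summand around a loop in another. The strongest results on this phenomenon are due to Boyd, Bregman and Steinebrunner. They prove that the space of decomposing sphere systems is contractible for $M\not\cong S^1\times S^2$ [BBS1]. Following a proposal of Hatcher, they then construct a map from $B\mathrm{Diff}(M)$ to the moduli space of the irreducible summands, and describe its fibre as a colimit over graphs [BBS2].

Here we solve Li's problem for an arbitrary target ∞-category. Our result describes all of these moduli spaces at once, together with their gluing maps and higher coherences. It also extends to decompositions along discs.

### 1.1. Main Results

Let $\mathcal C$ be a symmetric monoidal ∞-category and $A$ a framed $E_3$-algebra in $\mathcal C$. An *invariant trace* for a closed 3-manifold $P$ is a homotopy $\mathrm{Diff}(P)$-invariant map $\int_PA\to\mathbf 1$ out of factorization homology. Definition 2.2.3 makes sense of this even when $\mathcal C$ has no colimits.

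**Theorem 1.1.1.** *The space of symmetric monoidal functors $\mathrm{Sph}\to\mathcal C$ is equivalent to the space of the following data:*

- *a framed $E_3$-algebra $A$ in $\mathcal C$;*
- *an invariant trace $\tau_P\colon\int_PA\to\mathbf 1$ for each diffeomorphism class of closed connected oriented irreducible 3-manifolds $P$, including $S^3$;*

*such that the pairing $A\otimes A\to\int_{S^3}A\to\mathbf 1$ is nondegenerate.*

Thus there are no relations between the traces, and $S^1\times S^2$ needs no generator.

We can also allow bordisms with free boundary. Let $\mathrm{Sph}^\partial$ be the ∞-category of all such bordisms between disjoint unions of spheres and discs. The role of $A$ is then played by a framed Swiss-cheese algebra $(A,B)$, where $B$ is a framed $E_2$-algebra on which $A$ acts.

**Theorem 1.1.2.** *The space of symmetric monoidal functors $\mathrm{Sph}^\partial\to\mathcal C$ is equivalent to the space of the following data:*

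- *a framed Swiss-cheese algebra $(A,B)$ in $\mathcal C$;*
- *an invariant trace $\tau_P\colon\int_P(A,B)\to\mathbf 1$ for each diffeomorphism class of compact connected oriented 3-manifolds $P$ that are irreducible and boundary-irreducible;*

*such that $\tau_{S^3}$ induces a nondegenerate pairing on $A$ and $\tau_{D^3}$ induces one on $B$.*

In contrast with dimension two, there is no Cardy condition.

Finally, let $\mathcal M$ be the suboperad of the endomorphism operad of $S^2\in\mathrm{Sph}$ consisting of the connected bordisms with no $S^1\times S^2$ summand. The punctured 3-spheres in $\mathcal M$ form the framed $E_3$-operad. The punctured copies of an irreducible manifold $P$ form an infinitesimal bimodule $I_P$ over it.

**Theorem 1.1.3.** *The operad $\mathcal M$ is obtained from the framed $E_3$-operad by freely adjoining the infinitesimal bimodules $I_P$, for $P\not\cong S^3$ closed and irreducible.*

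We do not compare these descriptions with Li's conjectural point-set model. Nor do we treat surfaces of positive genus as objects.

The proof has three stages. In §2 we rewrite field theories as monoidal sections over an ∞-category whose morphisms cut 3-manifolds apart. In §3 we show that the fully decomposed manifolds are cofinal in it. In §4 we show that choosing outputs on the pieces does not change the space of sections, which reduces the problem to algebras and traces. The theorems are deduced in §5.

Several of these ideas have precedents. The first stage is a form of Lurie's unfolding of monoidal categories with duals [Lu, §3.3]. The second uses the surgery method of Hatcher [Ha2], and for spheres Proposition 3.2.2 is a variant of the contractibility theorem of [BBS1]. Giansiracusa [Gi] used disc systems to show that handlebodies are freely generated by the framed $E_2$-operad, and Müller–Woike [MW] classified the resulting theories in bicategories. Descriptions of cyclic operads by right modules are due to Willwacher [Wi] and Barkan–Steinebrunner (see [St, §4]). We prove directly everything of this kind that we need.

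### 1.2. Notation and Terminology

- Manifolds are smooth and compact. In dimensions 2 and 3 they are oriented, and diffeomorphisms and codimension 0 embeddings preserve orientations.
- We write $\mathcal S$ for the ∞-category of spaces, $\mathrm{PSh}$ for presheaves with Day convolution, and $y$ for the Yoneda embedding. By enlarging the universe we assume that $\mathcal C$ is small.
- A functor $\mathcal K\to\mathcal L$ is *cofinal* if and only if every $\mathcal K\times_{\mathcal L}\mathcal L_{x/}$ is weakly contractible. It is then a weak homotopy equivalence. We call this result and its dual *Theorem A* [HTT, 4.1.3.1].
- We use the bordism ∞-category $\mathrm{Bord}^\partial_3$ of [BSZ, §2]. A morphism is a manifold with corners whose boundary consists of the source, the target and a *free boundary*. The components of the source and target are its *legs*. The component of $M$ in a mapping space is the classifying space of the diffeomorphisms of $M$ fixing the legs.

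We will use the following four results.

**Theorem 1.2.1** (Barkan–Steinebrunner–Zhang [BSZ, §2.2])**.** *In any dimension $d$, the slice $(\mathrm{Bord}^\partial_d)_{Y/}$ is equivalent to the ∞-category $\mathrm{Mfd}_Y$ of bordisms starting at $Y$ and embeddings that fix $Y$ and respect the free boundary. An embedding corresponds to its complementary bordism. For $Y=\emptyset$ the equivalence is symmetric monoidal.*

**Theorem 1.2.2** (Smale [Sm], Hatcher [Ha1])**.** *The groups $\mathrm{Diff}(D^2\,\mathrm{rel}\,\partial)$ and $\mathrm{Diff}(D^3\,\mathrm{rel}\,\partial)$ are contractible.*

**Theorem 1.2.3** (Cobordism hypothesis in dimension one [Lu, §2.4]; see also [Har])**.** *Evaluation on the point and on the arc from two points to $\emptyset$ identifies symmetric monoidal functors from the unoriented 1-dimensional bordism ∞-category to $\mathcal C$ with objects of $\mathcal C$ carrying a nondegenerate, homotopy $\Sigma_2$-invariant pairing.*

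**Theorem 1.2.4** (Chu–Haugseng [CH, §§3.5, 5.1], with Barwick [Ba])**.** *For a set $X$, algebras in $\mathcal S$ over the operad for $X$-coloured operads are equivalent to ∞-operads with an essentially surjective map from $X$. If $\mathcal D$ is such an algebra, then the space of $\mathcal D$-algebra structures on objects $z\colon X\to\mathcal C$ is the space of maps from $\mathcal D$ to the endomorphism operad of $z$.*

A *right module* over an operad is a presheaf on its symmetric monoidal envelope. Equivalently, it is a system of operations valued in one extra colour that is never used as an input. Theorem 1.2.4 therefore also applies to operads equipped with a right module.

## 2. Field Theories as Monoidal Sections

This section contains the formal preparation. In §2.1 we prove two general facts about symmetric monoidal functors, and in §2.2 we apply them to bordisms. In §2.3 we express algebras with traces in the same language.

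### 2.1. Extending Symmetric Monoidal Functors

**Notation 2.1.1.** Let $\mathcal A$ be a small symmetric monoidal ∞-category. A commutative algebra $R$ in $\mathrm{PSh}(\mathcal A)$ is the same as a lax symmetric monoidal functor $\mathcal A^{\mathrm{op}}\to\mathcal S$. It is also the same as a symmetric monoidal functor $\mathrm{El}(R)\to\mathcal A$ that is a right fibration [Ra].

Given a symmetric monoidal functor $\mathcal K\to\mathcal A$, we write $\Gamma(\mathcal K,R)$ for the space of its symmetric monoidal lifts to $\mathrm{El}(R)$. In particular, $\Gamma(\mathrm{El}(R'),R)$ is the space $\mathrm{Map}(R',R)$ of algebra maps.

**Lemma 2.1.2.** *If a symmetric monoidal functor $\mathcal K\to\mathcal L$ over $\mathcal A$ is cofinal, then $\Gamma(\mathcal L,R)\to\Gamma(\mathcal K,R)$ is an equivalence.*

*Proof.* Regard symmetric monoidal ∞-categories as functors $\mathrm{Fin}_*\to\mathrm{Cat}_\infty$. Cofinal functors and right fibrations are both closed under finite products. Hence $\mathcal K\to\mathcal L$ is objectwise cofinal and $\mathrm{El}(R)\to\mathcal A$ is objectwise a right fibration. Cofinal functors are left orthogonal to right fibrations, and objectwise orthogonality implies orthogonality in a functor category. ∎

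For a symmetric monoidal functor $z\colon\mathcal A\to\mathcal C$, put $R_z=\mathcal C(z(-),\mathbf 1)$. This is a commutative algebra in $\mathrm{PSh}(\mathcal A)$.

**Proposition 2.1.3.** *Let $u\colon\mathcal A\to\mathcal A'$ be symmetric monoidal and essentially surjective. Suppose that the map*
$$y(a)\otimes R_u\to\mathcal A'(u(-),u(a))$$
*is an equivalence for all $a\in\mathcal A$. Then the space of symmetric monoidal extensions of $z\colon\mathcal A\to\mathcal C$ along $u$ is equivalent to $\mathrm{Map}(R_u,R_z)$. The hypothesis holds if all objects of $\mathcal A$ are dualizable.*

*Proof.* Restriction $u^*\colon\mathrm{PSh}(\mathcal A')\to\mathrm{PSh}(\mathcal A)$ is conservative and preserves colimits. It lifts to a right adjoint of the symmetric monoidal functor
$$\mathrm{Mod}_{R_u}(\mathrm{PSh}(\mathcal A))\to\mathrm{PSh}(\mathcal A').$$
By hypothesis the unit of this adjunction is invertible on the free modules $y(a)\otimes R_u$. These generate under colimits, so the adjunction is an equivalence.

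By the universal property of module categories [HA, §4.8.5], the colimit-preserving symmetric monoidal functors $\mathrm{PSh}(\mathcal A')\to\mathrm{PSh}(\mathcal C)$ extending $z_!$ correspond to algebra maps $z_!R_u\to\mathbf 1$. These are the algebra maps $R_u\to R_z$. Every such functor preserves representables, because $u$ is essentially surjective. This proves the first claim.

If $a$ is dualizable, both sides of the map in the hypothesis are $R_u(-\otimes a^\vee)$. ∎

### 2.2. The Bordism Categories

We prove Theorems 1.1.1 and 1.1.2 together. From now on, $(\mathcal B,\mathfrak F)$ denotes either $(\mathrm{Sph},\{S^2\})$ or $(\mathrm{Sph}^\partial,\{S^2,D^2\})$. A bordism with no free boundary can only factor into bordisms with no free boundary. Thus Theorem 1.2.1 describes the slices of $\mathcal B$ in both cases.

**Definition 2.2.1.** Let $\mathcal W$ be the ∞-category of unoriented 1-dimensional bordisms with components labelled by $\mathfrak F$. Its objects are finite labelled sets. We write $\mathrm{ev}_F\colon F\sqcup F\to\emptyset$ for the arc labelled $F$.

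The symmetric monoidal functor $i\colon\mathcal W\to\mathcal B$ replaces a component $W$ labelled $F$ by $W^{\mathrm{or}}\times_{\mathbb Z/2}F$. Here $W^{\mathrm{or}}$ is the orientation cover and $\mathbb Z/2$ acts on $F$ by a reflection, so the result is canonically oriented.

A morphism $X\to Y$ in $\mathcal W$ without circles has a contractible component in $\mathcal W(X,Y)$. We identify it with a label-preserving perfect *matching* of $X\sqcup Y$.

The functor $i$ is essentially surjective and all objects of $\mathcal W$ are dualizable. By Proposition 2.1.3, the extensions of $z\colon\mathcal W\to\mathcal C$ to $\mathcal B$ therefore form the space
$$\mathrm{Map}(R_i,R_z)=\Gamma(\mathcal E,R_z),\qquad\text{where }\ \mathcal E:=\mathrm{El}(R_i)=\mathcal W\times_{\mathcal B}\mathcal B_{/\emptyset}.\tag{1}$$

**Remark 2.2.2.** An object of $\mathcal E$ is a bordism $M\colon iX\to\emptyset$. A morphism to $N\colon iY\to\emptyset$ is a morphism $W\colon X\to Y$ with an identification $M\simeq N\circ iW$. In other words, $N$ is obtained from $M$ by removing the *necks* $iW$. The *dual graph* of the morphism has the components of $N$ as vertices and the arcs of $W$ as edges, with external ends indexed by $X$.

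**Definition 2.2.3.** The *plug* $B_F\colon\emptyset\to F$ is the ball if $F=S^2$, and the half-ball with flat face $D^2$ if $F=D^2$. Let $\mathrm{Disk}\subset\mathrm{Mfd}_\emptyset$ be the full subcategory on disjoint unions of plugs.

This is the envelope of an $\mathfrak F$-coloured operad $\mathcal D$, the *framed $E_3$-operad* or the *framed Swiss-cheese operad* respectively. A $\mathcal D$-algebra is thus a symmetric monoidal functor $A\colon\mathrm{Disk}\to\mathcal C$.

A manifold $P$ without legs defines a presheaf $E_P=\mathrm{Emb}(-,P)$ on $\mathrm{Disk}$. An *invariant trace* for $P$ is a map of presheaves
$$(E_P)_{h\mathrm{Diff}(P)}\to\mathcal C(A(-),\mathbf 1).$$
If the colimit $\int_PA=\operatorname{colim}_{\mathrm{Disk}_{/P}}A$ exists, this is an invariant map $\int_PA\to\mathbf 1$.

### 2.3. Operads with Traces

By an *operad with traces* we mean an $\mathfrak F$-coloured operad in spaces with a right module. A symmetric monoidal functor $z\colon\mathcal W\to\mathcal C$ determines one, denoted $\mathrm{End}(z)$. It consists of the endomorphism operad of the objects $z(F)$ and the module of maps to $\mathbf 1$. We now recover $\mathrm{End}(z)$ from $R_z$.

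**Definition 2.3.1.** Let $W\colon X\to Y$ be a matching, and suppose that each element of $X$ and $Y$ is designated an *input* or an *output*. An end of an arc is a *source* if it is an input of $X$ or an output of $Y$. The *defect* of an arc is its number of sources minus one.

Defects add when arcs are concatenated, because each junction is a source for exactly one of the two arcs meeting there.

**Definition 2.3.2.** A *corolla* is a finite labelled set with at most one output, all other elements being inputs. Let $\Phi$ be the category of finite families of corollas. A morphism $(X_v)_{v\in V}\to(Y_w)_{w\in V'}$ consists of:

- a matching $\coprod X_v\to\coprod Y_w$ with all defects zero, viewed as a graph with vertex set $V'$;
- a bijection from $V$ to the components of this graph, such that the component of $v$ is a tree with external ends $X_v$.

A single arc without vertices counts as a tree. Composition is concatenation of matchings.

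If $X_v$ has an output, its tree is an ordinary rooted tree. Otherwise its tree has exactly one vertex without an output, and all other vertices point towards that vertex. Hence $\Phi^{\mathrm{op}}$ is the envelope of the operad $\mathcal Q$ whose algebras are operads with traces. An operad with traces $\mathcal O$ is thus a strong symmetric monoidal presheaf on $\Phi$, and has a category of elements $\mathrm{El}(\mathcal O)\to\Phi$.

Composition in $\Phi$ creates no circles, so taking matchings defines a symmetric monoidal functor $\Phi\to\mathcal W$. Restricting a commutative algebra $R\in\mathrm{PSh}(\mathcal W)$ along $\mathcal Q\to\Phi^{\mathrm{op}}\to\mathcal W^{\mathrm{op}}$ gives an operad with traces $UR$.

**Proposition 2.3.3.**

1. *There is a natural equivalence $\mathrm{Map}(\mathcal O,UR)\simeq\Gamma(\mathrm{El}(\mathcal O),R)$.*
2. *There is an equivalence $UR_z\simeq\mathrm{End}(z)$, natural in $z\colon\mathcal W\to\mathcal C$. On underlying symmetric sequences it is given by the self-duality of the objects $z(F)$.*

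*Proof.* (1) The right side is the space of lax monoidal transformations $\mathcal O\to R|_\Phi$. A strong symmetric monoidal functor on an envelope is the operadic left Kan extension of its restriction to the operad, since the relevant slices have terminal objects. The claim follows by adjunction.

(2) Let $\mathcal R=\mathrm{CAlg}(\mathrm{PSh}(\mathcal W))$, and define $U'R=\mathrm{End}(\mathcal W\to\mathrm{Mod}_R)$. By duality, the functor $\mathrm{Mod}_{R_z}\to\mathrm{PSh}(\mathcal C)$ is fully faithful on the image of $\mathcal W$. Thus $U'R_z\simeq\mathrm{End}(z)$, and it suffices to show that $U\simeq U'$.

Let $\mathcal T$ be the category of finitely generated free $\mathcal Q$-algebras. Then $\mathcal Q$-algebras are the product-preserving presheaves on $\mathcal T$ [HTT, §5.5.8]. On a corolla $X$, both $UR$ and $U'R$ have the value $R(X)$, which is corepresented by $\mathrm{Sym}(y(X))$. So $U$ and $U'$ are corepresented by coproduct-preserving functors $L,L'\colon\mathcal T\to\mathcal R$ that agree on objects.

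They also agree after passing to the homotopy category $h\mathcal R$. Indeed, by the triangle identities, composing operations along a tree corresponds under duality to tensoring them and contracting along its edges.

The relevant mapping spaces in $\mathcal R$ are products of spaces of the form
$$\mathrm{Sym}\Big(\coprod_t y(X_t)\Big)(X)\simeq\coprod_{(k_t)}\mathcal W\Big(X,\coprod_t X_t^{\sqcup k_t}\Big)_{h\prod\Sigma_{k_t}}.$$
The component of a graph without circles is the classifying space of its automorphism group. These automorphisms fix the external ends and preserve the labels of the vertices and of the ends at each vertex.

The graphs arising from $\mathcal T$ are trees that have an external end or a unique vertex without an output. They therefore have no nontrivial automorphisms, and their components are contractible. Consequently $\mathcal T\times_{h\mathcal R}\mathcal R\to\mathcal T$ is an equivalence, so the space of lifts of $\mathcal T\to h\mathcal R$ to $\mathcal R$ is contractible. This gives $L\simeq L'$. The same uniqueness holds on the groupoid of corollas, which gives the last assertion. ∎

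## 3. The Cutting Theorem

We now turn to geometry. In §3.1 we define the pieces into which manifolds will be cut. In §3.2 we show that the poset of ways to cut a manifold into pieces is weakly contractible. In §3.3 we deduce that disjoint unions of pieces are cofinal in $\mathcal E$.

### 3.1. Atoms and Pieces

**Definition 3.1.1.** A *cut* in $M\in\mathcal E$ is a sphere in the interior, or a neatly embedded disc that misses the legs and has its boundary in the free boundary.

An *atom* is a connected manifold without legs in which every cut bounds a plug. The atoms are the manifolds $P$ of Theorem 1.1.1 or 1.1.2. By Alexander's theorem they include the doubles of the plugs, $P_{S^2}=S^3$ and $P_{D^2}=D^3$.

The *closure* $\widehat N$ of $N\in\mathcal E$ is obtained by plugging all its legs. We call $N$ a *piece* if $\widehat N$ is an atom. A leg of type $F$ of a piece $N$ is a *root* if $\widehat N\cong P_F$.

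By the disc theorem and the connectedness of $\mathrm{Diff}(F)$, a leg is a root if and only if plugging all the other legs gives $B_F$. A piece may have several roots or none. A cylinder $F\times I$ is a piece.

**Lemma 3.1.2.**

1. *Let $N$ be obtained by gluing a root of a piece $N_1$ to a leg of another piece $N_2$. Then $\widehat N\cong\widehat N_2$. In particular $N$ is a piece, and a leg of $N$ lying in $N_2$ is a root of $N$ if and only if it is a root of $N_2$.*
2. *A cut $S$ in a piece $N$ separates it into two pieces, and is a root of at least one of them.*
3. *If one of these two pieces contains a root $r$ of $N$, then $S$ is a root of the other.*

*Proof.* (1) Plugging the remaining legs of $N_1$ turns it into a plug.

(2) The cut bounds a plug $K\subset\widehat N$. Each plug used to form $\widehat N$ lies inside or outside $K$. Hence $S$ separates $N$ into $N_1=K\cap N$ and a manifold $N_2$. Then $N_1$ is a piece with root $S$, and $\widehat N_2\cong\widehat N$.

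(3) Suppose that $r$ lies in $N_2$. By (2) we may assume that $S$ is a root of $N_2$. Then $\widehat N_1\cong\widehat N$, which is $S^3$ or $D^3$. If $S$ is a disc, then $\widehat N_1$ has boundary and so is $D^3$. If $S$ is a sphere, then $\widehat N_2\cong S^3$, so $r$ is a sphere and $\widehat N_1\cong\widehat N\cong S^3$. In both cases $S$ is a root of $N_1$. ∎

Let $\mathcal P\subset\mathcal E$ be the full subcategory on disjoint unions of pieces, including $\emptyset$. By (2), a morphism of $\mathcal E$ with source in $\mathcal P$ has no circles, has a forest as its dual graph, and has its target in $\mathcal P$.

From now on, $\mathcal O$ denotes the operad with traces
$$\mathcal O=\Big(\mathcal D,\ \coprod_P(E_P)_{h\mathrm{Diff}(P)}\Big),$$
where $P$ runs over the diffeomorphism classes of atoms.

**Lemma 3.1.3.** *Taking complements of embeddings defines a map $\mathcal O\to\mathrm{End}(i)\simeq UR_i$. On a corolla $X$, it is an equivalence onto the components of $\mathcal B(iX,\emptyset)$ consisting of pieces for which the output, if there is one, is a root.*

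*Proof.* Theorem 1.2.1 gives a symmetric monoidal functor $\partial\colon\mathrm{Disk}\to\mathcal B_{\emptyset/}\to\mathcal B$. For every $K\in\mathcal B_{\emptyset/}$ it also gives a fibre sequence
$$\mathrm{Emb}(V,K)\to\mathcal B(\partial V,\partial K)\to\mathcal B(\emptyset,\partial K),$$
natural in $V\in\mathrm{Disk}$, where the fibre is taken over $K$.

If $K$ is a plug, its component in the base is contractible by Theorem 1.2.2. For the half-ball this follows from the fibration that restricts diffeomorphisms to the free boundary. So $\mathrm{Emb}(V,K)$ is the space of bordisms that become $K$ when their inputs are plugged.

If $K=P$ is an atom, its component is $B\mathrm{Diff}(P)$. The preimage of this component is $E_P(V)_{h\mathrm{Diff}(P)}$, and it consists of the pieces with closure $P$. ∎

### 3.2. Systems of Spheres and Discs

**Definition 3.2.1.** A finite set $\Sigma$ of disjoint cuts in $M$ is a *complete system* if every component of $M$ cut along $\Sigma$ is a piece. Let $\mathcal G(M)$ be the discrete poset of complete systems, ordered by inclusion.

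Cuts are actual submanifolds, and may be inessential or parallel. By Lemma 3.1.2(2), a system containing a complete system is complete.

**Proposition 3.2.2.** *The poset $\mathcal G(M)$ is weakly contractible.*

*Proof.* We first show that it is nonempty. By Kneser's theorem [He, Ch. 3] we can cut along spheres until all closures are irreducible. If a closure is not an atom, it contains a disc with essential boundary, and we cut along that disc. This preserves irreducibility and lowers the sum of the squares of the genera of the boundary surfaces, so the process terminates. At each stage the new cuts can be isotoped off the plugs.

For a finite set $\mathcal V$ of cuts, let $\mathcal G_{\mathcal V}$ be the poset of complete systems contained in $\mathcal V$. It suffices to show that each inclusion $\mathcal G_{\mathcal V}\to\mathcal G(M)$ is null-homotopic. Choose a complete system $\Sigma_0$ transverse to all members of $\mathcal V$, also along the boundary. We induct on the total number of components of the intersections of $\Sigma_0$ with members of $\mathcal V$.

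If this number is zero, the inclusions $\Sigma\subset\Sigma\cup\Sigma_0\supset\Sigma_0$ give a null-homotopy.

Otherwise choose $S_0\in\Sigma_0$ that meets a member of $\mathcal V$. Choose a point $p\in S_0$ lying on no member of $\mathcal V$, with $p\in\partial S_0$ if $S_0$ is a disc. For $S\in\mathcal V$, each circle or arc $\gamma$ of $S\cap S_0$ cuts off a disc or half-disc $D_\gamma\subset S_0$ not containing $p$.

Choose $(S,\gamma)$ so that $D=D_\gamma$ is minimal under inclusion. Then $D\cap S=\gamma$, and $D$ misses every member of $\mathcal V$ disjoint from $S$. Indeed, any further intersection component would lie in $D$ and cut off a smaller region.

The surface $D$ meets $S$ from one side. Let $Q$ be the union of a thin collar of $S$ on that side and a thin neighbourhood of $D$. Its frontier consists of $S$ and two new cuts $S_1,S_2$. There are three cases:

- If $S$ is a sphere, then $Q$ is a 3-sphere with three spherical legs.
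- If $S$ is a disc and $\gamma$ is a circle, then $Q$ is a ball with two disc legs and one spherical leg.
- If $\gamma$ is an arc, then $Q$ is a ball with three disc legs.

In each case $Q$ is a piece with root $S$. We take $Q$ thin enough that it misses all members of $\mathcal V$ disjoint from $S$. We also arrange that $S_1\cup S_2$ meets $\Sigma_0$ transversely, in one parallel copy of each component of $S\cap\Sigma_0$ other than $\gamma$.

Define order-preserving maps $\alpha,\beta\colon\mathcal G_{\mathcal V}\to\mathcal G(M)$ as follows. Both fix the systems not containing $S$. If $S\in\Sigma$, put
$$\alpha(\Sigma)=\Sigma\cup\{S_1,S_2\},\qquad\beta(\Sigma)=\alpha(\Sigma)\setminus\{S\}.$$
The system $\beta(\Sigma)$ is complete by Lemma 3.1.2(1), since forgetting $S$ glues $Q$ along a root to a different piece.

The inclusions $\Sigma\subset\alpha(\Sigma)\supset\beta(\Sigma)$ show that $\mathcal G_{\mathcal V}\to\mathcal G(M)$ is homotopic to $\beta$. The map $\beta$ factors through $\mathcal G_{\mathcal V'}$, where $\mathcal V'=(\mathcal V\setminus\{S\})\cup\{S_1,S_2\}$. This set has fewer intersections with $\Sigma_0$, which completes the induction. ∎

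### 3.3. Cofinality

**Theorem 3.3.1.** *The inclusion $\mathcal P\to\mathcal E$ is cofinal.*

For a bordism $K\colon iX\to iZ$, let
$$\mathrm{Fac}(K)=\mathcal W_{X/}\times_{\mathcal B_{iX/}}(\mathcal B_{iX/})_{/K}$$
be the ∞-category of factorizations $K\simeq N\circ iW$. It has the initial object $(\mathrm{id},K)$. By Theorem 1.2.1 it is the category of elements of the presheaf $W\mapsto\mathrm{Emb}(iW,K)$ on $\mathcal W_{X/}$, where embeddings fix $iX$. For $M\in\mathcal E$ we have $\mathcal E_{M/}=\mathrm{Fac}(M)$.

*Proof of Theorem 3.3.1.* Fix $M\colon iX\to\emptyset$. Let $\mathcal N\subset\mathrm{Fac}(M)$ be the full subcategory on the pairs $(W,N)$ with $N\in\mathcal P$. We must show that $\mathcal N$ is weakly contractible. Let $\mathcal N'\subset\mathcal N$ be the full subcategory where $W$ has no circles.

For $\Sigma\in\mathcal G(M)$, the embeddings that miss $\Sigma$ form a subpresheaf of $\mathrm{Emb}(-,M)$, contravariantly in $\Sigma$. Up to equivalence it is represented by the bordism $M_\Sigma\colon iX\to iZ$ obtained by removing open product neighbourhoods of the cuts. We obtain a $\mathcal G(M)^{\mathrm{op}}$-indexed diagram of right fibrations $\mathrm{Fac}(M_\Sigma)\to\mathrm{Fac}(M)$. Let $\mathcal N_\Sigma\to\mathcal N'$ be their restrictions to $\mathcal N'$.

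*Step 1: Each $\mathcal N_\Sigma$ is weakly contractible.* Let $\mathrm{ev}\colon Z\sqcup Z\to\emptyset$ and $\mathrm{coev}\colon\emptyset\to Z\sqcup Z$ be the duality data in $\mathcal W$. The triangle identity gives an endofunctor of $\mathrm{Fac}(M_\Sigma)$,
$$\Psi(W,N)=\big(W\sqcup\mathrm{coev},\ i(\mathrm{ev}\sqcup\mathrm{id}_Z)\circ(N\sqcup\mathrm{id}_{iZ\sqcup iZ})\big).$$
The morphisms $\mathrm{id}\sqcup\mathrm{coev}$ give a natural transformation $\mathrm{id}\to\Psi$.

Geometrically, $\Psi$ adds a neck on each side of each cut in $\Sigma$. The complement in $M$ of the enlarged set of necks is the disjoint union of $N$ and one cylinder for each cut. Since $M_\Sigma$ is a union of pieces, so is $N$, and $W$ has no circles. Therefore $\Psi$ takes all of $\mathrm{Fac}(M_\Sigma)$ into $\mathcal N_\Sigma$.

It follows that $\mathcal N_\Sigma$ is nonempty and that its identity is homotopic to a map factoring through $\mathrm{Fac}(M_\Sigma)$. The latter has an initial object, which proves the claim.

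*Step 2: $\mathcal N'$ is weakly contractible.* Fix $W$ without circles, and let $H$ be the space of embeddings $iW\to M$ with complement in $\mathcal P$. This is a union of components of the embedding space. Let $H_\Sigma\subset H$ be the open subset of embeddings that miss $\Sigma$.

For $\nu\in H$, consider the poset of complete systems missing $\nu$. Given finitely many of them, push the frontier of $\nu(iW)$ slightly into the complement, so that it misses them all. This gives a system $\Sigma_\nu$, which is complete because it cuts $M$ into cylinders and a copy of the complement. The inclusions $\Sigma\subset\Sigma\cup\Sigma_\nu\supset\Sigma_\nu$ show that the poset is weakly contractible.

The Seifert–van Kampen theorem of [HA, A.3.1] says that a diagram of open subsets has the whole space as its homotopy colimit if, at each point, the indices of the subsets containing it form a weakly contractible category. Thus $\operatorname{colim}_\Sigma H_\Sigma\simeq H$.

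Taking homotopy fibres, we see that the right fibrations $\mathcal N_\Sigma\to\mathcal N'$ have the terminal presheaf as their colimit. By Step 1 and Proposition 3.2.2,
$$|\mathcal N'|\simeq\operatorname{colim}_\Sigma|\mathcal N_\Sigma|\simeq|\mathcal G(M)|\simeq *.$$

*Step 3: $\mathcal N'\to\mathcal N$ is a weak homotopy equivalence.* We apply Theorem A. Let $x=(W,N)\in\mathcal N$. Since $\mathrm{Fac}(M)\to\mathcal W_{X/}$ is a right fibration, $\mathrm{Fac}(M)_{/x}$ is the ∞-category of factorizations $W\simeq W''\circ W'$ in $\mathcal W$. This splits as a product over the components of $W$.

Each circle of $W$ fills a component $S^1\times F$ of $M$, which is not a piece. On such a circle, the condition for lying in $\mathcal N'$ is that $W'$ be a nonempty union of arcs. On the rest of $W$, the terminal factorization satisfies the condition. Hence $\mathcal N'\times_{\mathcal N}\mathcal N_{/x}$ is the product of an ∞-category with a terminal object and copies of the ∞-category of nonempty finite unions of arcs in a circle.

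This last ∞-category is the paracyclic category, which is weakly contractible. One can also see this by running Steps 1 and 2 for 1-dimensional bordisms. Take $M$ to be an oriented circle, and replace complete systems by nonempty finite subsets. All the posets that occur are then filtered. ∎

## 4. Directed Pieces

By (1) and Theorem 3.3.1, a field theory is determined by its values on pieces. Pieces have no preferred outputs, whereas the operations of $\mathcal O$ do. In §4.1 we show that outputs can be chosen without losing cofinality. In §4.2 we compare the result with $\mathcal O$.

### 4.1. Choosing Outputs

**Definition 4.1.1.** A *direction* on $N\in\mathcal P$ is a set of roots, at most one in each component. These are the outputs, and all other legs are inputs.

Let $\mathcal P^+$ be the ∞-category of objects of $\mathcal P$ with a direction, whose morphisms are those morphisms of $\mathcal P$ in which all defects are nonnegative. Let $\mathcal P^0\subset\mathcal P^+$ be the wide subcategory in which all defects are zero.

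Both conditions depend only on homotopy classes, and both are closed under composition and disjoint union. So $\mathcal P^+$ and $\mathcal P^0$ are pullbacks of ordinary symmetric monoidal categories along $\mathcal P\to h\mathcal P$. The fibre of $\mathcal P^+\to\mathcal P$ over $N$ is the poset of directions on $N$, ordered by inclusion. Its least element is $\emptyset$.

We aim to prove the following.

**Proposition 4.1.2.** *The functor $\mathcal P^+\to\mathcal E$ is cofinal.*

This rests on a combinatorial fact about trees.

**Lemma 4.1.3.** *Let $f\colon M\to N$ be a morphism in $\mathcal P$, and fix a direction on $M$. Then the poset of directions on $N$ for which $f$ has nonnegative defects is weakly contractible.*

*Proof.* The poset is a product over the components of $M$, so we assume that $M$ is connected. If $N$ is empty, then $f$ consists of one arc. Its defect is nonnegative because $M$ has at most one output, so the poset is a point.

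Otherwise the dual graph is a tree with at least one vertex. We call its vertices, internal edges and external edges *cells*. Nonnegativity means two things: each internal edge is an output at one or both ends, and the edge at the output of $M$, if any, is an output of $N$.

For a cell $c$, let $d_c$ select at each vertex other than $c$ the leg pointing towards $c$. Every direction with nonnegative defects has this form. To see this, start at a vertex and follow outputs. We reach a vertex with no output, an edge that is an output at both ends, or an external edge. Call this cell $c$. Working outwards from $c$, each remaining internal edge must be the output of its end farther from $c$.

Call $c$ *permitted* if all the legs selected by $d_c$ are roots.

*Case 1: $M$ has an output $r$.* The only candidate is $d_r$, and we must show that $r$ is permitted. Let $v$ be a vertex and $e$ its edge towards $r$. If $e\neq r$, then by Lemma 3.1.2(3), $e$ is a root of the branch containing $v$. If $e=r$, it is a root of $M$. Now remove the other branches at $v$ one at a time. By Lemma 3.1.2(3) and (1), $e$ remains a root at each step. So it is a root of $v$.

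*Case 2: $M$ has no output.* Now all permitted cells occur. We have $d_c\subsetneq d_{c'}$ exactly when $c$ is a vertex and $c'$ is an incident edge. The nerve of the poset is therefore the full subgraph of the subdivided tree on the permitted cells.

This subgraph is nonempty. By Lemma 3.1.2(2) we can orient each internal edge away from a branch of which it is a root. Some vertex $v$ then has no outgoing internal edge. Case 1, applied to each branch at $v$, shows that $v$ is permitted.

The subgraph is also connected. If $c''$ lies between permitted cells $c$ and $c'$, then every leg pointing towards $c''$ points towards $c$ or $c'$, so $c''$ is permitted. A nonempty connected subgraph of a tree is contractible. ∎

*Proof of Proposition 4.1.2.* Let $\mathcal K\to\mathcal P$ be any functor, and put $\mathcal K^+=\mathcal K\times_{\mathcal P}\mathcal P^+$. For $b\in\mathcal K$, consider the inclusion of the fibre,
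$$\mathcal K^+_b\to\mathcal K^+\times_{\mathcal K}\mathcal K_{/b}.$$
Its comma categories are the posets of Lemma 4.1.3, so it is cofinal. The fibre has an initial object, so the target is weakly contractible. By Theorem A, $\mathcal K^+\to\mathcal K$ is a weak homotopy equivalence.

Now take $\mathcal K=\mathcal P\times_{\mathcal E}\mathcal E_{M/}$ and apply Theorem 3.3.1. ∎

### 4.2. Adjoining the Pairings

**Lemma 4.2.1.** *The map of Lemma 3.1.3 induces a symmetric monoidal equivalence $\mathrm{El}(\mathcal O)\simeq\mathcal P^0$ over $\mathcal W$.*

*Proof.* Under Proposition 2.3.3(1), that map corresponds to the functor $\mathrm{El}(\mathcal O)\to\mathcal E$ sending a family of pieces to its disjoint union. Remembering the outputs lifts this functor to $\mathcal P^0$. The lift is essentially surjective by Lemma 3.1.3.

The space $\mathcal P^0(M,N)$ is the disjoint union, over matchings $W$ with zero defects, of the spaces of diffeomorphisms $M\cong N\circ iW$ fixing the legs. Such a diffeomorphism consists of a bijection from the components of $M$ to those of the dual graph, together with a diffeomorphism on each component. The dual graph is a forest, so $W$ and the bijection form a morphism of $\Phi$. This is exactly the description of the mapping space in $\mathrm{El}(\mathcal O)$. ∎

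Let $c_F\in\mathcal P^0$ be the cylinder $i(\mathrm{ev}_F)$ with no output. The group $\Sigma_2$ acts on it by exchanging the legs. The arc $\mathrm{ev}_F$ lifts to a $\Sigma_2$-invariant morphism $c_F\to\emptyset$ in $\mathcal P^+$, of defect one.

**Proposition 4.2.2.** *The symmetric monoidal ∞-category $\mathcal P^+$ is obtained from $\mathcal P^0$ by freely adjoining the $\Sigma_2$-invariant morphisms $c_F\to\emptyset$.*

*Proof.* Let $u\colon\mathcal P^0\to\mathcal P^+$ be the inclusion, and put $J=\coprod_F y(c_F)_{h\Sigma_2}\in\mathrm{PSh}(\mathcal P^0)$. The morphisms $c_F\to\emptyset$ define an algebra map $\mathrm{Sym}(J)\to R_u$. We claim that
$$y(N)\otimes\mathrm{Sym}(J)\to\mathcal P^+(u(-),N)$$
is an equivalence for every $N$. The case $N=\emptyset$ then gives $R_u\simeq\mathrm{Sym}(J)$, and Proposition 2.1.3 finishes the proof.

For $k=(k_F)_{F\in\mathfrak F}$, put $c^k=\coprod_F c_F^{\sqcup k_F}$ and $G_k=\prod_F\Sigma_2\wr\Sigma_{k_F}$. Evaluated at $M$, our map is
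$$\coprod_k\mathcal P^0(M,N\sqcup c^k)_{hG_k}\to\mathcal P^+(M,N).$$

Fix a morphism in the target, with matching $W$. Since $\mathcal E\to\mathcal W$ is a right fibration, the fibre of $\mathcal E(M,N\sqcup c^k)\to\mathcal E(M,N)$ over it can be computed in $\mathcal W$. It is the set of ways to insert the components of $c^k$ into the arcs of $W$ as bivalent vertices with numbered ends.

By additivity of defects, an insertion lies in $\mathcal P^0$ exactly when it places one vertex on each arc of defect one and none on the other arcs. Such insertions exist for exactly one value of $k$. They form a free transitive $G_k$-set, so the homotopy fibre of our map is contractible. ∎

## 5. Classification of Field Theories

In §5.1 we combine the preceding results to prove Theorems 1.1.1 and 1.1.2. We draw some consequences in §5.2, and prove Theorem 1.1.3 in §5.3.

### 5.1. The Universal Property

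By Lemma 3.1.3, the cylinder $i(\mathrm{ev}_F)$ is a homotopy $\Sigma_2$-fixed point $\epsilon_F$ in the module part of $\mathcal O$. It lies in the connected space $E_{P_F}(B_F\sqcup B_F)_{h\mathrm{Diff}(P_F)}$. Its value on an algebra with traces is the pairing that appears in Theorems 1.1.1 and 1.1.2.

**Proposition 5.1.1.** *For every commutative algebra $R$ in $\mathrm{PSh}(\mathcal W)$ there is a fibre sequence*
$$\mathrm{Map}(R_i,R)\to\mathrm{Map}(\mathcal O,UR)\to\prod_{F\in\mathfrak F}R(F\sqcup F)^{h\Sigma_2}.$$
*The first map restricts along $\mathcal O\to UR_i$ and the second evaluates at the points $\epsilon_F$. The fibre is taken over $(\mathrm{ev}_F^*1)_F$, where $1\in R(\emptyset)$ is the unit.*

*Proof.* By Proposition 4.1.2 and Lemma 2.1.2,
$$\mathrm{Map}(R_i,R)=\Gamma(\mathcal E,R)\simeq\Gamma(\mathcal P^+,R).$$
By Proposition 2.3.3(1) and Lemma 4.2.1, $\mathrm{Map}(\mathcal O,UR)\simeq\Gamma(\mathcal P^0,R)$. Under these equivalences the first map is restriction to $\mathcal P^0$.

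Apply Proposition 4.2.2 to functors into $\mathrm{El}(R)$ and into $\mathcal W$. It shows that extending $s\in\Gamma(\mathcal P^0,R)$ to $\mathcal P^+$ amounts to giving, for each $F$, a $\Sigma_2$-invariant morphism $s(c_F)\to 1$ over $\mathrm{ev}_F$. Since $\mathrm{El}(R)\to\mathcal W$ is a right fibration, this is a path from $s(c_F)$ to $\mathrm{ev}_F^*1$ in $R(F\sqcup F)^{h\Sigma_2}$. ∎

*Proof of Theorems 1.1.1 and 1.1.2.* Let $\mathrm{Alg}^\tau(\mathcal C)$ be the space of $\mathcal D$-algebras in $\mathcal C$ with an invariant trace for each atom. Let $\mathrm{Pair}(\mathcal C)$ be the space of $\mathfrak F$-indexed families of objects with $\Sigma_2$-invariant pairings. Lemma 3.1.3 and evaluation at the points $\epsilon_F$ give maps
$$\mathrm{Map}^\otimes(\mathcal B,\mathcal C)\xrightarrow{\ \rho\ }\mathrm{Alg}^\tau(\mathcal C)\xrightarrow{\ \pi\ }\mathrm{Pair}(\mathcal C).$$

The composite restricts a functor to $\mathcal W$ and evaluates it on the arcs $\mathrm{ev}_F$. By Theorem 1.2.3, this evaluation identifies $\mathrm{Map}^\otimes(\mathcal W,\mathcal C)$ with the components of $\mathrm{Pair}(\mathcal C)$ where all pairings are nondegenerate. It therefore suffices to show that $\rho$ is an equivalence on the fibres over each $z\colon\mathcal W\to\mathcal C$.

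By (1), the fibre of $\pi\rho$ is $\mathrm{Map}(R_i,R_z)$. By Theorem 1.2.4, the fibre of $\pi$ is the fibre of
$$\mathrm{Map}(\mathcal O,\mathrm{End}(z))\to\prod_F\mathcal C\big(z(F)^{\otimes2},\mathbf 1\big)^{h\Sigma_2}$$
over $(z(\mathrm{ev}_F))_F$. The natural equivalence of Proposition 2.3.3(2) identifies the map between these fibres with the equivalence of Proposition 5.1.1 for $R=R_z$. ∎

### 5.2. Consequences

**Corollary 5.2.1.** *Suppose that $\mathcal C$ has colimits. Let $A$ be a framed $E_3$-algebra with a nondegenerate invariant trace for $S^3$. The space of its extensions to a field theory on $\mathrm{Sph}$ is*
$$\prod_{P\not\cong S^3}\mathcal C\Big(\big({\textstyle\int_P}A\big)_{h\mathrm{Diff}(P)},\ \mathbf 1\Big),$$
*where $P$ runs over closed irreducible manifolds. In particular, an extension always exists if $\mathcal C$ has a zero object, as for chain complexes or spectra.* ∎

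If $\mathcal C$ is an ordinary category, then $A$ is just a commutative algebra. The presheaves $E_P$ have connected values, so an invariant trace is just a map $A\to\mathbf 1$. By nondegeneracy this is the same as a map $\mathbf 1\to A$. We thus recover Li's presentation.

**Corollary 5.2.2.** *Let $M$ be a compact oriented 3-manifold. Let $P_1,\dots,P_n$ be the atoms other than $S^3$ and $D^3$ obtained from a complete system in $M$. There are maps*
$$B\mathrm{Diff}(M)\to B\mathrm{Diff}(P_1\sqcup\dots\sqcup P_n)$$
*that are the identity when $M$ is such an atom, and that extend to a symmetric monoidal functor on $\mathrm{Sph}^\partial$.*

*Proof.* Let $G$ be the free $E_\infty$-space on $\coprod B\mathrm{Diff}(P)$, where $P$ runs over the atoms other than $S^3$ and $D^3$. Let $\mathcal C$ be the symmetric monoidal ∞-category with one object and endomorphisms $G$. Apply Theorem 1.1.2 to the constant algebra, with the unit as the trace for $S^3$ and $D^3$, and the tautological traces for the other atoms.

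Cutting $M$ into pieces shows that $B\mathrm{Diff}(M)$ lands in the component of $P_1+\dots+P_n$ in $G$. This component is $B\mathrm{Diff}(P_1\sqcup\dots\sqcup P_n)$. ∎

For decompositions along spheres, a map of this kind was first constructed in [BBS2].

**Corollary 5.2.3.** *The classifying space of $\mathcal B$ is the infinite loop space of $\bigoplus_P\Sigma^{\infty+1}_+B\mathrm{Diff}(P)$, where $P$ runs over all atoms.*

*Proof.* The space $|\mathcal B|$ is connected, hence grouplike. Let $\mathcal C$ be a grouplike $E_\infty$-space. Since $\mathrm{Disk}$ has an initial object, the space of $\mathcal D$-algebras in $\mathcal C$ is contractible. An invariant trace is then a map $B\mathrm{Diff}(P)\to\Omega\mathcal C$, and nondegeneracy is automatic. So both infinite loop spaces corepresent the same functor. ∎

**Remark 5.2.4.** The 2-dimensional analogue of Theorem 1.1.1 is false. The only closed oriented surface in which every circle bounds a disc is $S^2$. The preceding proof would therefore identify $|\mathrm{Bord}_2|$ with the infinite loop space of $\Sigma^{\infty+1}_+BSO(3)$, whose third rational homotopy group vanishes. But $|\mathrm{Bord}_2|\simeq\Omega^{\infty-1}MTSO(2)$ by [GMTW], and its third rational homotopy group is $\mathbb Q$.

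### 5.3. The Operad of the 2-Sphere

*Proof of Theorem 1.1.3.* Take $\mathcal B=\mathrm{Sph}$. The operations of $\mathcal M$ are the connected bordisms with one output in which every sphere separates. They are closed under composition by uniqueness of prime decompositions.

Let $\Phi^r\subset\Phi$ be the full subcategory in which every corolla has an output. Operads are the strong symmetric monoidal presheaves on $\Phi^r$. The proof of Lemma 4.2.1 describes $\mathrm{El}(\mathcal M)$. Its objects are disjoint unions of operations of $\mathcal M$, and its morphisms are the morphisms of $\mathcal E$ with zero defects. Here outputs need not be roots. Let $\mathcal P^r\subset\mathrm{El}(\mathcal M)$ be the full subcategory on unions of pieces.

For $M\in\mathrm{El}(\mathcal M)$, the dual graph of any morphism $M\to N$ in $\mathcal E$ is a forest. There is exactly one choice of outputs on $N$ for which the defects vanish, namely the legs pointing towards the outputs of $M$. Hence $\mathrm{El}(\mathcal M)_{M/}\simeq\mathcal E_{M/}$, and $\mathcal P^r\to\mathrm{El}(\mathcal M)$ is cofinal by Theorem 3.3.1. For any operad $\mathcal X$, Lemma 2.1.2 over $\Phi^r$ now gives
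$$\mathrm{Map}(\mathcal M,\mathcal X)\simeq\Gamma(\mathcal P^r,\mathcal X).$$

Label each piece by its closure. By Lemma 3.1.2, a tree of pieces glues to a piece exactly when at most one label differs from $S^3$. The result then has that label, or the label $S^3$ if there is none.

Let $\Phi'$ be the version of $\Phi^r$ with labelled corollas and this rule for morphisms. Its opposite is the envelope of the operad governing an operad together with one infinitesimal bimodule for each $P\not\cong S^3$. The ∞-category $\mathcal P^r$ is the category of elements of $(\mathcal D,(I_P))$ over $\Phi'$. The pullback of $\mathcal X$ to $\Phi'$ is $\mathcal X$ with copies of itself as the bimodules.

Therefore $\Gamma(\mathcal P^r,\mathcal X)$ is the space of operad maps $\mathcal D\to\mathcal X$ together with maps $I_P\to\mathcal X$ of infinitesimal $\mathcal D$-bimodules. This is the required universal property. ∎
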